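\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\A}{\mathbb A}\newcommand{\C}{\mathbb C}\newcommand{\JJ}{\mathbb J}
\newcommand{\cO}{\mathcal O}\newcommand{\cR}{\mathcal R}\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}\newcommand{\cL}{\mathcal L}\newcommand{\cV}{\mathcal V}
\newcommand{\cJ}{\mathcal J}\newcommand{\cD}{\mathcal D}
\newcommand{\sH}{\mathscr H}\newcommand{\sL}{\mathscr L}
\newcommand{\fp}{\mathfrak p}\newcommand{\fd}{\mathfrak d}\newcommand{\ff}{\mathfrak f}
\newcommand{\fm}{\mathfrak m}\newcommand{\fI}{\mathfrak I}
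\newcommand{\one}{\mathbf 1}\newcommand{\kb}{\bar k}\newcommand{\ta}{{}^\tau}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\Sht}{\mathrm{Sht}}\newcommand{\Ad}{\mathrm{Ad}}
\DeclareMathOperator{\Nm}{Nm}\DeclareMathOperator{\Nrd}{Nrd}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Fr}{Fr}\DeclareMathOperator{\Sec}{Sec}\DeclareMathOperator{\dv}{div}

\title{A higher Gross--Zagier formula with arbitrary ramification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a higher Gross--Zagier formula for every cuspidal automorphic representation of $\GL_2$ over a global function field, every separable quadratic extension, and every Hecke character of that extension compatible with the central character. There is no condition on the conductors, on the characteristic, or on the order of the derivative. The Heegner--Drinfeld cycles lie on smooth integral models of moduli spaces of shtukas attached to quaternion orders.
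\end{abstract}

\maketitle

\section{Introduction}

Yun and Zhang \cite{YZ17,YZ19} found that, over a function field $F$, the central derivatives of the base change $L$-function of a cuspidal representation $\pi$ of $\mathrm{PGL}_2$ are self-intersection numbers of Heegner--Drinfeld cycles on moduli spaces of shtukas. They take the conductor of $\pi$ square-free. Bieker \cite[Theorem 1.1]{Bie26} allows multiplicities at the places that split in the quadratic extension $F'$. In all three papers the characteristic is odd and there is no twist by a character of $F'$. Moreover the conductor is square-free at the inert places and prime to the discriminant of $F'/F$. For the value and the first derivative these restrictions are unnecessary, by Qiu's function field version \cite{Qiu} of the formulas of Waldspurger \cite{Wal85} and Yuan--Zhang--Zhang \cite{YZZ13}.

Here we remove all of these restrictions for derivatives of every order.

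\subsection{Statement of the main results}
Let $F$ be the function field of a smooth, projective, geometrically connected curve $X$ of genus $g$ over $k=\mathbb F_q$, where $q$ is any prime power. Let $F'/F$ be any separable quadratic field extension. Write $\nu\colon X'\to X$ for the corresponding cover, $\eta$ for its quadratic character, and $\A,\A'$ for the adeles of $F,F'$. The discriminant of $\nu$ is a divisor $\sum\delta_x x$ of degree $\rho$.

Let $\pi$ be a unitary cuspidal automorphic representation of $\GL_2(\A)$. Let $\chi$ be a character of $F'^\times\backslash\A'^\times$ whose restriction to $\A^\times$ is the central character of $\pi$. Put $\Pi=\tilde\pi_{F'}\otimes\chi$. Let $\ff$ be the conductor of $\Pi$, write its norm as $\sum c_xx$, and put $\deg\ff=\sum c_x\deg x$. The function
\[
\sL(s)=q^{(4g-4+\rho+\frac12\deg\ff)s}\,L(\Pi,\tfrac12+s)
\]
satisfies $\sL(-s)=\varepsilon\sL(s)$, where $\varepsilon=\pm1$ is the root number. We call a place $x$ \emph{odd} if $c_x$ is odd. Both $\nu$ and $\Pi$ are ramified at such a place.

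For every $r\ge0$ with $(-1)^r=\varepsilon$ we construct a smooth stack $\Sht^r$ of dimension $2r$ over $\kb$ and a proper $r$-cycle $Z$ on it, the Heegner--Drinfeld cycle. We also define a cycle $Z^\natural$ by adding to $Z$ explicit vertical cycles above the odd places. Thus $Z^\natural=Z$ if there is no odd place. Let $\langle\ ,\ \rangle_\chi$ be the intersection pairing twisted by $\chi$, see \eqref{eq:pairing}. The spherical Hecke algebra $\sH$ away from the bad places acts on proper cycles, and it acts on $\pi$ by a character $\lambda_\pi$. We put $Z_\pi=e_\pi*Z$, where $e_\pi\in\sH$ projects automorphic functions onto $\pi$ (Lemma \ref{lem:projector}).

\begin{theorem}\label{thm:main}
Let $\pi$, $F'$ and $\chi$ be as above and let $(-1)^r=\varepsilon$. Then, for all $f\in\sH$,
\begin{equation}\label{eq:main}
\langle f*Z_\pi,Z^\natural\rangle_\chi=\lambda_\pi(f)\,\frac{C}{(-\log q)^r}\,\sL^{(r)}(0).
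\end{equation}
The self-intersection number of $Z_\pi$ is
\begin{equation}\label{eq:self}
\langle Z_\pi,Z_\pi\rangle_\chi=\frac{C}{(-\log q)^r}\,\frac{d^r}{ds^r}\Big|_{s=0}\Big(\sL(s)\prod_{x\ \mathrm{odd}}\frac{q_x^{s/2}+q_x^{-s/2}}2\Big).
\end{equation}
The constant $C$ is non-zero and independent of $r$.
\end{theorem}

To give the constant, write $L(\Pi_x,\frac12+s)=P_x(q_x^{-s})^{-1}$ with $P_x(T)=1+a_{1,x}T+a_{2,x}T^2+\cdots$. Let $L^\ff(\pi,\Ad,s)$ be the adjoint $L$-function without its factors at the places with $c_x>0$. Then
\begin{equation}\label{eq:C}
C=\frac{q^{2-2g+\rho/2-\deg\ff}}{2L^\ff(\pi,\Ad,1)}\prod_xC_x,\qquad
C_x=\begin{cases}
1&c_x=\delta_x=0,\\
1/2&c_x=0<\delta_x,\\
L(\eta_x,1)\,(1-\eta_x(\varpi_x)a_{2,x})&\delta_x=0<c_x,\\
1-a_{1,x}^2&c_x,\delta_x>0.
\end{cases}
\end{equation}

Under the hypotheses of \cite{Bie26} there is no odd place, and \eqref{eq:self} has the form of the formula given there; see Remark \ref{rem:compare}. Odd places do occur in general, for instance when $\chi=1$ and $\pi$ is Steinberg at a ramified place. Formula \eqref{eq:self} shows that the vertical correction in \eqref{eq:main} cannot then be omitted. It does not affect the leading term.

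\begin{corollary}
The order of vanishing of $L(\Pi,s)$ at $s=\frac12$ is the least $r$ with $(-1)^r=\varepsilon$ and $\langle Z_\pi,Z_\pi\rangle_\chi\ne0$. For this $r$ the class of $Z_\pi$ in the compactly supported cohomology of $\Sht^r$ is non-zero.
\end{corollary}

\subsubsection{Moduli spaces of shtukas}
The stack $\Sht^r$ is attached to an order in the adelic quaternion algebra selected by the local root numbers, as in the theorem of Tunnell and Saito \cite{Tun83,Sai93}. The order contains the integers of $F'$, as do those of Gross and Prasad \cite{GP91}, but its discriminant is read off from $\Pi$ and not from $\pi$. The character $\chi$ enters through a level structure along a commutative quotient of the order. Because the quotient is commutative, this level structure still makes sense when the legs meet the bad places.

\begin{theorem}\label{thm:geometry}
The stack $\Sht^r$ is a separated Deligne--Mumford stack. It is smooth of relative dimension $r$ over the whole of $X'^r_{\kb}$.
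\end{theorem}

Our $\pi$-component is the cycle-theoretic one of \cite[\S1.4]{YZ17}. That is, in the quotient of $\sH*Z$ by the radical of the pairing, $Z_\pi$ is the $\lambda_\pi$-eigencomponent of $Z$. We do not prove a spectral decomposition of the entire cohomology of $\Sht^r$. Where one is available, $e_\pi$ can be chosen to induce the cohomological projection.

\subsection{Overview and proof strategy}
In place of the relative trace formula of \cite{YZ17,YZ19,Bie26} we use the kernel of Gross and Zagier \cite{GZ86,YZZ13}, a theta series times an Eisenstein series. Over function fields it was used for $r=1$ by R\"uck and Tipp \cite{RT00}. A related kernel appears for general $r$ in the work of Chen and Howard \cite{CH} on everywhere unramified unitary shtukas.

Section \ref{sec:analytic} computes the $\pi$-component of the kernel. The main point is that the bad local integrals are truncations of the Laurent expansion of a gamma factor, so that no classification of the ramified representations is needed. This was suggested by Soudry's description of gamma factors by Bessel functions \cite{Sou84}.

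Section \ref{sec:geometry} constructs the stacks and computes the intersection numbers for every Hecke operator. The computation reduces to two formulas in rank one, Lemmas \ref{lem:length} and \ref{lem:chern}. For \'etale covers in odd characteristic these are due to Yun--Zhang and Feng--Yun--Zhang \cite{YZ17,FYZ24,FYZ}. We give proofs that allow wild ramification. Section \ref{sec:key} compares the two sides.

\section{Automorphic representations, $L$-functions and the analytic kernel}\label{sec:analytic}

\subsection{Setup}
A bar, or $\sigma$, denotes the conjugation of $F'/F$. The symbols $F_x,\cO_x,\fp_x,\varpi_x,v_x,q_x$ have their usual meaning. We write $\cO'_x$ for the integers of $F'_x=F'\otimes F_x$ and $\fd_x$ for the different. Let $H$ be the norm one torus of $F'/F$. Put
\[
a(y)=\begin{pmatrix}y&0\\0&1\end{pmatrix},\quad n(t)=\begin{pmatrix}1&t\\0&1\end{pmatrix},\quad n^-(t)=\begin{pmatrix}1&0\\t&1\end{pmatrix},\quad \mathrm w=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.
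\]

Fix a finite non-empty set $\Sigma$ of places outside which $\pi$, $\chi$ and $\nu$ are unramified. Fix a character $\psi$ of $F\backslash\A$ with conductor $\cO_x$ at all $x\in\Sigma$. Let $d$ be an idele, trivial on $\Sigma$, such that $\psi_x$ has conductor $d_x\cO_x$. Then $|d|=q^{2g-2}$. ``Spherical'' refers to $K_x=a(d_x)\GL_2(\cO_x)a(d_x)^{-1}$. The numbers $\lambda_x=\epsilon(\eta_x,\frac12,\psi_x)$ have product $1$, and $\lambda_x=\eta_x(d_x)$ if $\delta_x=0$. Additive measures are self-dual. The measures on $F_x^\times$ and $H(F_x)$ give volume $1$ to the maximal compact subgroups.

The Weil representation $\omega$ of $\mathrm{SL}_2(F_x)$ on $C_c^\infty(F'_x)$ is defined in every characteristic \cite[\S1]{JL70}. It satisfies
\[
\omega(n(t))\Phi(\alpha)=\psi(t\Nm\alpha)\Phi(\alpha),\qquad \omega(\mathrm w)\Phi(\alpha)=\lambda_x^{-1}\int\Phi(u)\psi(-\tr\alpha\bar u)\,du .
\]
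Let $W_\Phi$ be the function on $\GL_2(F_x)$ that vanishes where the determinant is not a norm and is otherwise given by
\[
W_\Phi(a(\Nm h)g_1)=|\Nm h|^{1/2}\int_{H(F_x)}\chi(th)\,\omega(g_1)\Phi(th)\,dt\qquad(g_1\in \mathrm{SL}_2(F_x)).
\]
It lies in the $\psi$-Whittaker model of the automorphic induction $\theta_x$ of $\chi_x$ \cite[\S\S3--4]{JL70}.

We use the following standard facts. We have $\tilde\Pi\cong\Pi^\sigma$, so $\ff$ is $\sigma$-invariant and $c_x$ is even if $\delta_x=0$. The numbers $\varepsilon_x=\chi_x(-1)\epsilon(\Pi_x,\frac12,\psi_x\circ\tr)$ are signs with product $\varepsilon$. By the local Langlands correspondence \cite{LRS93} and inductivity, $L(\tilde\pi_x\times\theta_x,s)=L(\Pi_x,s)$ and, with $T=q_x^s$,
\begin{equation}\label{eq:gamma}
\chi_x\eta_x(-1)\,\gamma(\tilde\pi_x\times\theta_x,\tfrac12+s,\psi_x)^{-1}=\varepsilon_xT^{2\delta_x}G_x(T),\qquad G_x(T)=T^{c_x}\frac{P_x(T)}{P_x(T^{-1})}
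\end{equation}
for $x\in\Sigma$. Since $\pi_x$ is unitary and generic, $P_x$ has no zero with $|T|\le1$. If $c_x>0$, then $\deg P_x\le2$ when $\delta_x=0$, and $\deg P_x\le1$ when $\delta_x>0$. In particular $C\ne0$. Finally, the central character of $\Pi_x$ is $z\mapsto\chi_x(z/\bar z)$, and its conductor divides $\ff_x$. Hence
\begin{equation}\label{eq:chi}
\text{if }\delta_x=0,\text{ then }\chi_x\text{ is trivial on }H(F_x)\cap\cO_x'^\times\cap(1+\ff_x).
\end{equation}

\subsection{Local test functions}
For $\Psi\in C_c^\infty(F_x^2)$ put $\Psi^\flat(u,v)=\int\Psi(u,v')\psi(-vv')\,dv'$ and
\[
f_\Psi(g)=|\det g|^{\frac12+s}\int\Psi^\flat((0,t)g)\,\eta(t)|t|^{1+2s}d^\times t,\qquad
w_\Psi(b)=|b|^s\int\Psi(tb,t^{-1})\,\eta(t)|t|^{2s}d^\times t.
\]
Then $f_\Psi$ is a section of a principal series. Its $\psi^{-1}$-Kirillov function is
\[
\int f_\Psi(\mathrm wn(t)a(b))\psi(t)\,dt=|b|^{1/2}w_\Psi(b).
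\]

Fix $\kappa\in\{0,\frac12\}$. Put $\kappa_x=\kappa$ if $x$ is odd and $\kappa_x=0$ otherwise. Put
\[
n_x=\lceil c_x/2\rceil,\qquad m_x(b)=v_x(b)-n_x+\delta_x,\qquad \Phi_x=\one_{1+\ff_x\fd_x^{-1}} .
\]
For the rest of this subsection and the next we drop the index $x$, except in $\Phi_x$, $\Psi_x$, $w_x$, $\kappa_x$ and $C_x$. Write $T=q_x^s$, $p=q_x^{-1}$ and $\eta^\circ=\eta\one_{\cO^\times}$. If $\delta=0$, write $\eta_0=\eta(\varpi)$. Define
\[
\Psi_x=\begin{cases}
T^n\,\one_{\fp^n}\otimes\one_{\cO}&\delta=0,\\
T^{n-\delta-\kappa_x}\,\one_{\fp^{n-\delta}}\otimes\eta^\circ+\varepsilon T^{\delta-n+\kappa_x}\,\eta^\circ\otimes\one_{\fp^{n-\delta}}&c,\delta>0,\\
T^{-\delta}\,\one_{\fp^{-\delta}}\otimes\eta^\circ+\varepsilon T^{\delta}\,\eta^\circ\otimes\one_{\fp^{1-\delta}}&c=0<\delta.
\end{cases}
\]
The function $w_x=w_{\Psi_x}$ vanishes if $m=m_x(b)$ is negative. Otherwise
\begin{equation}\label{eq:w}
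w_x(b)=\begin{cases}
\sum_{i=0}^m\eta_0^iT^{2i-m}&\delta=0,\\
T^{-m-\kappa_x}+\varepsilon\eta(b)T^{m+\kappa_x}&\delta>0,\ (m,c)\ne(0,0),\\
1&\delta>0,\ m=c=0.
\end{cases}
\end{equation}

\subsection{Local Rankin--Selberg integrals}
Let $x\in\Sigma$. The $\psi$-Whittaker model of $\pi$ has the invariant inner product $(W_1,W_2)=\int W_1\overline{W_2}(a(y))\,d^\times y$. For Whittaker functions $W$ of $\pi$ and $W'$ of $\theta$, and a section $f$, the Rankin--Selberg integral is
\[
\ell(W,W',f)=\iint(\overline WW'f)(a(y)n^-(t))\,\frac{d^\times y}{|y|}\,dt=\iint(\overline WW'f)(a(y)\mathrm wn(t))\,\frac{d^\times y}{|y|}\,dt.
\]
It converges for $\Re s\gg0$. For $f=f_\Psi$ it lies in $L(\Pi,\frac12+s)\,\C[T^{\pm1}]$ \cite[Theorem 2.7]{JPSS83}. By invariance $\ell(W,W',f)=(W^*,W)$ for a unique $W^*$, which depends equivariantly on $W'\otimes f$. Define
\[
\JJ(W'\otimes f)=W^*(1).
\]
Thus $\JJ(W'\otimes f)=\ell(W_j,W',f)$ for $j\gg0$, where $W_j(a(y))=\one_{1+\fp^j}(y)/\vol(1+\fp^j)$.

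\begin{lemma}\label{lem:locality}
If $\sum_iW'_i(a(y))w_{\Psi_i}(b)=0$ whenever $y-b\in1+\fp^j$, for some $j$, then $\sum_i\JJ(W'_i\otimes f_{\Psi_i})=0$.
\end{lemma}
\begin{proof}
Averaging a tensor under the operators $\psi(-t)n(t)$, $t\in\fp^{-j}$, does not change $\JJ$. In the tensor product of the Kirillov models it multiplies by $\one_{1+\fp^j}(y-b)$. For generic $s$ both representations are irreducible and embed into their Kirillov models. So the average of the given tensor is zero.
\end{proof}

\begin{proposition}\label{prop:local}
We have $\varepsilon=1$ if $c=0$, and $\varepsilon=\eta_0^n$ if $\delta=0$. With $e=n-c/2-\kappa_x$,
\[
\JJ(W_{\Phi_x}\otimes f_{\Psi_x})=\lambda^{-1}C_x\,p^{c-\delta/2}\,T^{\delta+c/2}L(\Pi,\tfrac12+s)\cdot
\begin{cases}(T^e+T^{-e})/2&c>0,\\ L(\pi,\Ad,1)^{-1}&c=0.\end{cases}
\]
\end{proposition}
\begin{proof}
Nothing changes if $(\pi,\chi)$ is replaced by a twist $(\pi\otimes\mu,\chi\cdot\mu\circ\Nm)$. If $c=\delta=0$, then by \eqref{eq:chi} we may take $\chi$, and hence $\pi$, unramified. Let $W^\circ$ be the normalized spherical vector. Then $\ell(W^\circ,W_{\Phi_x},f_{\Psi_x})=(1+p)L(\Pi,\frac12+s)$ and $(W^\circ,W^\circ)=(1+p)L(\pi,\Ad,1)$, which gives the claim. From now on $(c,\delta)\ne(0,0)$.

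\emph{Step 1: truncation.} For a $\sigma$-stable ideal $\mathfrak a\subset\cO'$ of norm $\fp^N$ put $\Phi^N=\one_{1+\mathfrak a\fd^{-1}}$, so that $\Phi_x=\Phi^c$. Let $p^NA_N(s)$ and $p^NB_N(s)$ be the values of $\JJ(W_{\Phi^N}\otimes f_\Psi)$ for
\[
\Psi=\one_{\fp^{-l}}\otimes\eta^\circ\qquad\text{and}\qquad\Psi=\eta^\circ\otimes\one_{\fp^{-l}},\qquad l\gg0,
\]
respectively. On $\fp^{-l}$ the two functions $w_\Psi$ are $|b|^s$ and $\eta(b)|b|^{-s}$. So $A_N$ and $B_N$ do not depend on $l$, by Lemma \ref{lem:locality}.

The local functional equation \cite[Theorem 2.7]{JPSS83} says the following. If one replaces $s$ by $-s$ and $\Psi^\flat(u,v)$ by $\widehat{\Psi^\flat}(v,-u)$, and inserts $\eta\circ\det$ in the integral, then $\ell$ is multiplied by $\chi(-1)\gamma(\tilde\pi\times\theta,\frac12+s,\psi)$. This replaces $\Psi(u,v)$ by $\Psi(-v,-u)$, and $\eta\circ\det=1$ on the support of $W_\Phi$. By \eqref{eq:gamma},
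\begin{equation}\label{eq:FE}
A_N(s)=\Gamma(s)B_N(-s),\qquad B_N(s)=\Gamma(s)A_N(-s),\qquad\text{where }\Gamma=\varepsilon T^{2\delta}G.
\end{equation}

The section that defines $B_N$ satisfies $f_\Psi(\mathrm wn(t))=p^{-l}\one_{\fp^l}(t)$. Hence
\[
p^NB_N=\int(\overline{W_j}W_{\Phi^N})(a(y)\mathrm w)\,|y|^{s-1/2}\,d^\times y .
\]
Up to a constant independent of $N$, the function $p^{-N}|y|^{-1/2}W_{\Phi^N}(a(y)\mathrm w)$ is the integral of $\chi(u)\psi(-\tr u)$ over the $u\in\mathfrak a^{-1}$ of norm $y$. This integral vanishes if $v(y)<-N$.

Suppose $v(y)\ge-N$ and $N\ge c$. We claim that enlarging $\mathfrak a^{-1}$ does not change the integral. This is clear if $F'$ is a field. In the split case write $N=2n'$, so $n'\ge1$. If one coordinate of $u$ is outside $\fp^{-n'}$, then the other is inside. The average of $\psi(-\tr tu)$ over $t\in H\cap(1+\mathfrak a)$ is then zero, and $\chi(t)=1$ by \eqref{eq:chi}. This proves the claim.

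Expand rational functions as Laurent series in $T^{-1}$, and let $[\ ]_{\le N}$ discard the powers $T^i$ with $i>N$. We have shown
\begin{equation}\label{eq:trunc}
B_N=[B_{N'}]_{\le N}\qquad(N'\ge N\ge c).
\end{equation}

\emph{Step 2: large level.} Let $n'$ be large. Then $W_{\Phi^{2n'}}(a(y))=h\,\one_{1+\fp^{n'}}(y)$ with $h=\vol(H\cap(1+\fp^{n'}\fd^{-1}))$. We have $h=L(\eta,1)p^{n'}$ if $\delta=0$. We have $h=\frac12p^{n'-\delta}$ if $\delta>0$, because $z/\bar z\in1+\fp^i\fd$ exactly when $z\in F^\times(\cO+\fp^i\cO')^\times$.

Take $\Psi^\flat=\one_{\fp^l}\otimes\eta^\circ$ with $l=n'+\max(\delta,1)$. Then $f_\Psi(n^-(t))=\one_{\fp^l}(t)$. The Fourier transform of $\eta^\circ$ is $\one_\cO-p\one_{\fp^{-1}}$ if $\delta=0$, and $\lambda p^{\delta/2}\eta\one_{\varpi^{-\delta}\cO^\times}$ if $\delta>0$. So $w_\Psi$ is supported on $\fp^{n'}$. With $Y=\eta_0T^2$, it is given there by
\begin{equation}\label{eq:small}
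w_\Psi(b)=\begin{cases}\dfrac{(1-pY^{-1})|b|^s-(1-p)Y^{-n'}\eta(b)|b|^{-s}}{1-Y}&\delta=0,\\[6pt] \lambda p^{\delta/2}T^{-2\delta}|b|^s&\delta>0.\end{cases}
\end{equation}
Let $W'$ and $W''$ be the vectors of $\theta$ and $\pi$ with Kirillov function $\one_{1+\fp}$. Both are fixed by $n^-(\fp^l)$, as $n'$ is large. By Lemma \ref{lem:locality},
\begin{equation}\label{eq:value}
\JJ(W_{\Phi^{2n'}}\otimes f_\Psi)=h\,\JJ(W'\otimes f_\Psi)=h\int_{\fp^l}(W'',n^-(t)W_j)\,dt=hp^l .
\end{equation}
By the same lemma, \eqref{eq:small} turns this into a linear relation between $A_{2n'}$ and $B_{2n'}$.

\emph{Step 3: the case $\delta=0$.} Here $c=2n>0$. The relation is
\[
(1-pY^{-1})A_{2n'}-(1-p)Y^{-n'}B_{2n'}=p(1-Y)L(\eta,1).
\]
Replacing $s$ by $-s$ and using \eqref{eq:FE} gives a second relation. The system has determinant $p(1-Y)(1-Y^{-1})$ and solution
\[
\frac{A_{2n'}}{L(\eta,1)}=\frac{1-pY}{1-Y^{-1}}+\frac{(1-p)Y^{-n'}}{1-Y}\Gamma,\qquad
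\frac{B_{2n'}}{L(\eta,1)}=\frac{1-pY^{-1}}{1-Y}\Gamma+\frac{(1-p)Y^{n'}}{1-Y^{-1}}.
\]
The first summand of $B_{2n'}$ has degree at most $c$ in $T$, since $\deg P\le2$. So by \eqref{eq:trunc} and \eqref{eq:FE} both formulas remain true for $n'=n$. The function $W_{\Phi_x}(a(y))$ is supported on $1+\fp^n$, and for $b\in\fp^n$ we have
\[
w_x(b)=\frac{T^n}{1-Y}|b|^s+\frac{\eta_0^nT^{-n}}{1-Y^{-1}}\eta(b)|b|^{-s}.
\]
Substituting, we find
\[
\frac{\JJ(W_{\Phi_x}\otimes f_{\Psi_x})}{p^cL(\eta,1)}=\frac{T^n}{1-Y^{-1}}+\frac{\eta_0^nT^{-n}}{1-Y}\Gamma=\frac{T^n}{P(T^{-1})}\cdot\frac{\eta_0^n\varepsilon P(T)-YP(T^{-1})}{1-Y}.
\]
In the inert case $a_1=0$. So in both cases $P(T)=P(T^{-1})\ne0$ at $Y=1$. The left side has no pole there, and hence $\varepsilon=\eta_0^n$. The last fraction is then $1-\eta_0a_2$.

\emph{Step 4: the case $\delta>0$.} Put $C_0=\frac12\lambda^{-1}p^{-\delta/2}$. Now \eqref{eq:value} says $A_{2n'}=C_0T^{2\delta}$. By \eqref{eq:FE} and \eqref{eq:trunc},
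\[
B_N=\varepsilon C_0[G]_{\le N}\qquad(N\ge c).
\]
Suppose $c>0$. Then $[G]_{\le c}=G-a_1T^{c+1}=(1-a_1^2)T^c/P(T^{-1})$, and $A_c=C_0(1-a_1^2)T^{2\delta}/P(T^{-1})$. Since $\Nm(1+\ff\fd^{-1})\subset1+\fp^{n-\delta}$, we have
\[
\JJ(W_{\Phi_x}\otimes f_{\Psi_x})=p^c\big(T^{n-\delta-\kappa_x}A_c+\varepsilon T^{\delta-n+\kappa_x}B_c\big).
\]
This is the asserted value.

Suppose $c=0$. Then $G$ has a pole in $\C^\times$, so its expansion is infinite and $B_0\ne0$. As $\Phi^0$ is $H$-invariant, $\chi$ must be trivial on $H$. After a twist, $\chi=1$. Inertia then acts on the parameter of $\pi$ by $1\oplus1$ or $\eta\oplus\eta$. After a further twist by $\eta$ we may assume $\pi$ unramified. Thus $\varepsilon=1$ and $P=1+a_1T+pT^2$. One computes
\[
P(T^{-1})[G]_{\le1}=(1-p)(1+p+a_1T),\qquad P(T^{-1})[G]_{\le0}=(1-p)(1+p-a_1^2-pa_1T^{-1}).
\]
By Lemma \ref{lem:locality} and \eqref{eq:FE},
\[
\JJ(W_{\Phi_x}\otimes f_{\Psi_x})=T^{-\delta}A_0+pT^\delta B_1=\frac{C_0T^\delta}{P(T^{-1})}(1-p)\big((1+p)^2-a_1^2\big).
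\]
The product of the last two factors is $L(\pi,\Ad,1)^{-1}$.
\end{proof}

\subsection{The kernel function}
Let $\Phi=\bigotimes\Phi_x$ and $[H]=H(F)\backslash H(\A)$. For $h\in\A'^\times$ and $g_1\in\mathrm{SL}_2(\A)$ put
\[
\Theta(a(\Nm h)g_1)=|\Nm h|^{1/2}\int_{[H]}\chi(th)\sum_{\alpha\in F'}\omega(g_1)\Phi(\alpha th)\,dt.
\]
By Poisson summation and Hasse's norm theorem, this extends uniquely to a left $\GL_2(F)$-invariant function on the kernel of $\eta\circ\det$. Extend it by zero to $\GL_2(\A)$. Its Whittaker function is $\prod W_{\Phi_x}$.

Let $E(g,s)$ be the Eisenstein series of the section $\prod f_{\Psi_x}$. Poisson summation in the second variable gives
\[
E(n(t)a(y),s)=|y|^{1/2}\sum_{b\in F}w(b,y)\psi(-bt),\qquad w(b,y)=\prod_xw_x(by)\quad(b\ne0).
\]
Put $\Psi=\bigotimes\Psi_x$. By Tate's functional equation, the constant term is the sum of the analytically continued integrals
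\[
w(0,y)=|y|^s\int\Psi(0,t)\eta(t)|t|^{-2s}d^\times t+|y|^s\int\Psi(ty,0)\eta(t)|t|^{2s}d^\times t .
\]
With the signs found in Proposition \ref{prop:local} this becomes
\begin{equation}\label{eq:const}
w(0,y)=q^{-ms}L(\eta,-2s)+\varepsilon\eta(y)q^{ms}L(\eta,2s),\qquad m=\sum_x(m_x(y)+\kappa_x)\deg x .
\end{equation}

The \emph{kernel function} is $\Xi_s=\Theta\cdot E(\cdot,s)$. It has the same central character as $\pi$. It is fixed by $K=K_\Sigma\prod_{x\notin\Sigma}K_x$, for a principal congruence subgroup $K_\Sigma$ independent of $s$ and $\kappa$. We also require $\pi^K\ne0$. Cusp forms have compact support modulo the center, so $\Xi_s$ has an orthogonal projection $\Xi_{s,\pi}\in\pi^K$. For an automorphic function $\Xi$ put $W_\Xi(g)=\int_{F\backslash\A}\Xi(n(t)g)\psi(-t)\,dt$.

\begin{theorem}\label{thm:analytic}
We have $W_{\Xi_{s,\pi}}(1)=C\,\sL(s)\prod_{x\ \mathrm{odd}}\cosh\big((\frac12-\kappa)s\log q_x\big)$.
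\end{theorem}
\begin{proof}
Use the measure $|y|^{-1}dt\,d^\times y\,dk$ in the coordinates $n(t)a(y)k$, with $\vol(K_x)=1$. For $x\in\Sigma$ it induces $(1+q_x^{-1})^{-1}$ times the measure in $\ell$. Put $v=\prod_{x\in\Sigma}(1+q_x^{-1})^{-1}$. Let $\varphi\in\pi$ have local Whittaker functions $W_j$ on $\Sigma$, with $j\gg0$, and the normalized spherical ones elsewhere.

The spherical Eisenstein series whose section has value $\zeta_F(2s)$ at $1$ is asymptotic to $\frac12q^{3-3g}\zeta_F(s)$ at its pole $s=1$. Unfolding it gives the usual formula for the Petersson product:
\[
(\varphi',\varphi)=2q^{3g-3}\,v\,L^\Sigma(\pi,\Ad,1)\,W_{\varphi'}(1)\qquad(\varphi'\in\pi^K).
\]
For $x\notin\Sigma$ the section $f_{\Psi_x}$ is spherical, with value $\vol(\cO_x)\lambda_x|d_x|^{1+2s}L(\eta_x,1+2s)$ at $1$. So unfolding $E$ gives
\[
(\Xi_s,\varphi)=q^{g-1+(4g-4)s}\,v\,L^\Sigma(\Pi,\tfrac12+s)\prod_{x\notin\Sigma}\lambda_x\prod_{x\in\Sigma}\JJ(W_{\Phi_x}\otimes f_{\Psi_x}).
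\]
Take $\varphi'=\Xi_{s,\pi}$, and use Proposition \ref{prop:local} and $\prod\lambda_x=1$.
\end{proof}

\section{Moduli spaces of shtukas for quaternion orders and special cycles}\label{sec:geometry}

Fix $r$ with $(-1)^r=\varepsilon$. Stacks are over $\kb$. A breve denotes completed base change to $\kb$, and $\tau$ is the Frobenius of $\kb$ or of a test scheme $S$. We identify a point of $X'(S)$ with its graph. We write $\cO'$ for the structure sheaf of $X'\times S$, viewed as an algebra on $X\times S$.

Choose a divisor $\fm\ge\sum n_xx$ with support $\Sigma$, and let $U\subset\prod\cO_x^\times$ be the subgroup of units congruent to $1$ modulo $\fm$. We take $\fm$ so large that
\begin{equation}\label{eq:m}
\text{every element of $U$ is the norm of a unit idele that fixes $\Phi$ and lies in $\ker\chi$.}
\end{equation}

\subsection{Quaternion orders}
For every $x$ we choose $\gamma_x\in F_x$ and $\mu_x\in\cO'_x$ with
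\[
v_x(\gamma_x)=n_x,\qquad\eta_x(\gamma_x)=\varepsilon_x,\qquad\gamma_x\equiv\Nm\mu_x\pmod{\fp_x^{\delta_x}} .
\]
If $\delta_x=0$, take $\gamma_x=\varpi_x^{n_x}$ and $\mu_x=0$. If $\delta_x>0$, let $\varpi'_x$ be a uniformizer of $F'_x$ and take $\mu_x=\varpi_x'^{\,n_x}$. Then take $\gamma_x=\Nm\mu_x$ if $\varepsilon_x=1$. Otherwise multiply $\Nm\mu_x$ by a unit that is not a norm and is congruent to $1$ modulo $\fp_x^{\delta_x-1}$. The signs in Proposition \ref{prop:local} show that these choices have the required properties.

Drop the index $x$. In the quaternion algebra $F'\oplus F'j$, with $j^2=\gamma$ and $jz=\bar zj$, put
\[
R=\{\alpha+\beta j:\ \beta\in\fd^{-1},\ \alpha-\mu\beta\in\cO'\}=\cO'\oplus\cO'\xi,\qquad\xi=(\vartheta-\bar\vartheta)^{-1}(\mu+j),
\]
where $\cO'=\cO[\vartheta]$. The reduced trace and norm of $\xi$ are integral, and $\xi z-\bar z\xi\in\cO'$ for $z\in\cO'$. So $R$ is an order. It is normalized by $j=\vartheta\xi-\xi\vartheta$. If $c$ is odd, then $\mu\in\varpi'\cO'$, so $\varpi'$ also normalizes $R$ and $\varpi'^{-1}j\in R$. Put
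\[
\fI=Rj\quad(c\text{ even}),\qquad\fI=\varpi'^{-1}Rj\quad(c\text{ odd}).
\]
This is a two-sided ideal containing $j$, so $R/\fI$ is commutative. If $c=0$, then $\fI=R$.

\begin{lemma}\label{lem:cong}
Complete at a $\kb$-point above $x$. Let $\varphi=\alpha+\beta j$ with $\beta\in\breve\fd^{-1}$ and $\Nrd\varphi\in1+\gamma\breve\cO$. Then $\varphi\in1+\breve\fI$ implies $\alpha\in1+\ff\breve\fd^{-1}$. The converse holds, except when $c=0<\delta$ and $v(\Nm\beta)=-\delta$. In that case exactly one of $\varphi$ and $\varpi'^{-1}\varphi\varpi'$ lies in $\breve R$.
\end{lemma}
\begin{proof}
This is clear if $\delta=0$. Let $\delta>0$ and put $e=2n-c\in\{0,1\}$, $\alpha'=(\alpha-1)/\gamma$ and $\beta_*=\mu\alpha'$. Since $\varphi-1=(\beta+\alpha'j)j$, the condition $\varphi\in1+\breve\fI$ means
\[
\alpha'\in\varpi'^{-e}\breve\fd^{-1}\qquad\text{and}\qquad\beta-\beta_*\in\varpi'^{-e}\breve\cO'.
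\]
Assume the first condition. Then $\Nm\beta\equiv\tr\alpha'+\gamma\Nm\alpha'\equiv\Nm\beta_*$ modulo $\breve\fp^{-e}$. Put $i=-e-v(\Nm\beta_*)$, so that $i\le\delta-n$. If $i\le0$, the second condition follows at once. Otherwise $\Nm(\beta/\beta_*)\in1+\breve\fp^i$, and the second condition says $\beta/\beta_*\in U^i:=1+\varpi'^i\breve\cO'$.

For $1\le i\le\delta$ the norm maps $U^i$ onto $1+\breve\fp^i$ \cite[V, \S3]{Ser79}. By Hilbert 90, the kernel of the norm is generated by its intersection with $U^\delta$ and by $\bar\varpi'/\varpi'$. The latter element lies in $U^{\delta-1}$ and has order two modulo $U^\delta$. So the second condition is automatic if $i<\delta$. If $i=\delta$, which is the exceptional case, it holds for exactly one of $\beta$ and $\beta\bar\varpi'/\varpi'$.
\end{proof}

For $f\in\breve F_x'^\times$ let $\deg_xf$ be the sum of its valuations at the $\kb$-points of $X'$ above $x$. The next lemma is a form of Dwork's description of the norm residue symbol.

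\begin{lemma}\label{lem:parity}
Let $b\in F_x^\times$ and $\beta,f\in\breve F_x'^\times$ satisfy $\Nm\beta=b$ and $\tau\beta/\beta=\bar f/f$. Then $\eta_x(b)=(-1)^{\deg_xf}$.
\end{lemma}
\begin{proof}
If $b=\Nm\beta_0$ with $\beta_0\in F'_x$, write $\beta=\beta_0\bar z/z$. Then $f\in(\tau z/z)\breve F_x^\times$ has even degree. Conversely, suppose $x$ is non-split and $\deg_xf$ is even. By Lang's theorem $f\in(\tau z/z)\breve F_x^\times$ for some $z$. Then $\beta z/\bar z$ is fixed by $\tau$ and has norm $b$.
\end{proof}

We now globalize. Choose $\gamma',u\in\breve\A'^\times$, trivial outside $\Sigma$, with $\Nm\gamma'=\gamma$ and $\tau\gamma'/\gamma'=\bar u/u$. By Lemma \ref{lem:parity} the divisor $Q=\dv u$ has degree congruent to $r$ modulo $2$. Multiplying $u$ by an element of $\breve F_x^\times$ for some $x\in\Sigma$, we arrange $\deg Q=r$.

The element $j_0=\gamma'^{-1}j$ has square $1$, and $\tau j_0=uj_0u^{-1}$. Let $\cR$ be the sheaf of orders on $X_{\kb}$ in $(F'\oplus F'j_0)\otimes\kb$ with completions $\breve R_x$. The Frobenius of this algebra that fixes $j_0$ is $u^{-1}\tau(\cdot)u$. Therefore $\ta\cR=u^{-1}\cR u$. Outside $\Sigma$, the order $\cR$ is the matrix algebra $\mathcal End(\nu_*\cO_{X'})$.

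\subsection{Shtukas}
An \emph{$\cR$-bundle} on $X\times S$ is a right $\cR$-module that is \'etale locally free of rank one. These form an algebraic stack \cite[Proposition 1]{Hei10}. For an $\cR$-bundle $\cE$ and a line bundle $\cL$ on $X'\times S$ put
\[
\cE^\phi=\ta\cE\otimes_{\ta\cR}u^{-1}\cR,\qquad\cL^\phi=\ta\cL(Q).
\]
Then $(\cL\otimes_{\cO'}\cR)^\phi=\cL^\phi\otimes_{\cO'}\cR$.

Let $y\in X'(S)$ have local equation $t$. The subring
\[
\cR_y=\cO'+t\cR=\cO'\oplus\cO't\xi=\cO'+\cR\bar t
\]
satisfies $t^{-1}\cR_yt=\cR_{\sigma y}$. A \emph{modification of $\cE$ at $y$} is a subsheaf $\cF$ that is locally of the form $e\cR_y$, for a generator $e$ of $\cE$. Such an $e$ is unique up to $\cR_y^\times$. So $\cF$ determines an $\cR$-bundle $\cE^-\subset\cF$ with local generator $et$.

The sheaf $\cF$ is the preimage of the line spanned by $e$ in the rank two bundle $\cE/\cE\bar t$ on $S$. The lines spanned by generators form an open subset of the associated $\mathbb P^1$-bundle. Hence the modifications at $y$ form a smooth curve over $S$. Away from $\Sigma$ they are the usual elementary modifications of rank two bundles.

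We attach two invertible modules to a pair $(\cE,\cL)$:
\[
\Lambda=(\cE/\cE\fI)\otimes_{\cO'}\cL^{-1}\ \text{ over }\ \prod_x(R_x/\fI_x)\otimes\cO_S,\qquad
\Delta=(\Nrd\cE\otimes\Nm\cL^{-1})|_{\fm\times S}.
\]
Local generators $e$ of $\cE$ and $l$ of $\cL$ give generators $[e,l]$ of both. For a modification, the rule $[e,l]\mapsto[et,lt]$ identifies them with the modules attached to $(\cE^-,\cL(-y))$. The rule is well defined. Indeed, $g=\alpha+t\beta\xi\in\cR_y$ and $t^{-1}gt=\alpha+\beta\xi t$ have the same reduced norm, and the same image in the commutative ring $\cR/\fI$. Similarly, $\ta[e,l]\mapsto[\ta e\,u^{-1},\ta l\,u^{-1}]$ identifies $\ta\Lambda$ and $\ta\Delta$ with the modules attached to $(\cE^\phi,\cL^\phi)$.

\begin{definition}
Consider the following data over $S$:
\begin{enumerate}
\item legs $y_1,\dots,y_r\in X'(S)$, line bundles $\cL_i=\cL_0(y_1+\dots+y_i)$ on $X'\times S$, and an isomorphism $\cL_r\cong\cL_0^\phi$;
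\item $\cR$-bundles $\cE_0,\dots,\cE_r$, modifications $\cF_i$ of $\cE_i$ at $y_i$ with $\cE_i^-=\cE_{i-1}$, and an isomorphism $\cE_r\cong\cE_0^\phi$;
\item generators of $\Lambda$ and $\Delta$ that are fixed by the resulting isomorphisms $\Lambda\cong\ta\Lambda$ and $\Delta\cong\ta\Delta$.
\end{enumerate}
The stack $\Sht_1^r$ classifies the data (1), and $\Sht^r$ classifies the data (1)--(3). Both are taken modulo simultaneous twisting by the groupoid $\Pic_X(k)$.
\end{definition}

By Lang's theorem, $\Sht_1^r\to X'^r$ is a torsor under the finite groupoid $\Pic_{X'}(k)/\Pic_X(k)$. It is therefore proper and \'etale. Its degree is $2L(\eta,0)$, by the class number formula.

The following lemma controls homomorphisms of shtukas.

\begin{lemma}\label{lem:sec}
Let $S$ be noetherian and let
\[
\cV_0\supset\cV_1^\flat\subset\cV_1\supset\dots\supset\cV_r^\flat\subset\cV_r\cong\ta\cV_0
\]
be vector bundles on $X\times S$. Suppose that $\cV_{i-1}/\cV_i^\flat$ and $\ell_i=\cV_i/\cV_i^\flat$ are line bundles on the graph of a point $x_i\in X(S)$. Then the scheme $\Sec(\cV)$ of compatible sections of the chain is finite and unramified over $S$. Locally it is cut out by $r$ equations in an \'etale $S$-scheme. Its conormal sheaf has a filtration whose graded pieces are quotients of $\ell_1^\vee,\dots,\ell_r^\vee$.
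\end{lemma}
\begin{proof}
Locally on $S$, choose a large effective divisor $A$ on $X$ that avoids the $x_i$. The direct images $V_i$ and $V_i^\flat$ of the twists by $A$ are then vector bundles. The polar part of a compatible section is Frobenius-invariant, so its vanishing is an open and closed condition. We may therefore work with the chain $V$.

Choose isomorphisms $g_i\colon V_i\to V_{i-1}$ that extend the identity of $V_i^\flat$. The equations $v_{i-1}=g_iv_i$ and $v_r=\ta v_0$ define a finite \'etale $S$-scheme. In it, the compatible sections are the common zeros of the images $\epsilon_i\in\ell_i$ of the $v_i$. On the first infinitesimal neighborhood of this zero scheme, $v_r=\ta v_0$ does not depend on the choices. Hence $\epsilon_i$ does not depend on them modulo $\epsilon_{i+1},\dots,\epsilon_r$. So the local filtrations glue.
\end{proof}

For two points of $\Sht^r$ with the same legs, take $\cV_i=\mathcal Hom_\cR(\cE_i,\cE'_i)$, and let $\cV_i^\flat$ consist of the maps that carry $\cF_i$ into $\cF'_i$. Locally the two inclusions of $\cV_i^\flat$ are $\cR_{y_i}\subset\cR$ and $\cR_{\sigma y_i}\subset\cR$, so the lemma applies. The reduced norm of a compatible section is Frobenius-invariant. Its zero scheme is thus locally constant on $\Sec(\cV)$.

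\begin{proof}[Proof of Theorem \ref{thm:geometry}]
The stack is algebraic by construction. Isomorphisms form an open and closed part of $\Sec(\cV)$, so the diagonal is finite and unramified. Along a square-zero extension, $\cE_0^\phi$ has a canonical lift, and the data (3) lift uniquely. A lift of a shtuka over a given lift of (1) is thus a successive lift of $\cF_r,\dots,\cF_1$. So $\Sht^r\to\Sht_1^r$ is smooth of relative dimension $r$.
\end{proof}

\subsection{Hecke action}
Let $\sH=\C[h_x:x\notin\Sigma]$. It has a basis $h_D$ indexed by the effective divisors on $X-\Sigma$. This basis is defined by multiplicativity in coprime divisors and by
\begin{equation}\label{eq:hecke}
h_xh_{ix}=h_{(i+1)x}+q_x\chi(\varpi_x)h_{(i-1)x}.
\end{equation}
On automorphic functions with the central character of $\pi$, the element $h_D$ acts through the integral matrices whose determinant has divisor $D$. Let $\varpi_D$ be an idele with divisor $D$ that is trivial on $\Sigma$.

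An idele $z\in\A'^\times$ acts on $\Sht^r$ by $\cL_i\mapsto z\cL_i=\cL_i(-\dv z)$ and $[e,l]\mapsto[e,zl]$. The group $F'^\times$ and an open subgroup act trivially on cycles. For a proper $r$-cycle $Z_1$ and an $r$-cycle $Z_2$, both with complex coefficients, put
\begin{equation}\label{eq:pairing}
\langle Z_1,Z_2\rangle_\chi=\int_{F'^\times\backslash\A'^\times}\chi(z)\,(Z_1\cdot z\overline{Z_2})\,dz .
\end{equation}
The measure gives volume $1$ to the unit ideles with norm in $U$. On each of our cycles the degree of $\Nrd\cE_0\otimes\Nm\cL_0^{-1}$ is bounded, and $z$ shifts it by $\deg z$. So the integral is a finite sum. In the first variable, the pairing factors through the $\chi$-coinvariants of $\A'^\times$.

Let $\mathcal P=\Sht^r\times_{\Sht_1^r}\Sht^r$, which is smooth of dimension $3r$. Let $\Sht^r(D)\to\mathcal P$ classify the compatible maps $\varphi_i\colon\cE_i\to\cE'_i$ that respect the data (3) and have $\dv\Nrd\varphi_i=D$. It is open and closed in $\Sec(\cV)$.

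Near $D$ these maps are isogenies of rank two shtukas, and elsewhere they are isomorphisms. So each projection $\Sht^r(D)\to\Sht^r$ is closed in a product of Quot schemes, hence proper. It is finite \'etale where the legs avoid $D$.

\begin{lemma}\label{lem:dim}
The fibers of $\Sht^r(D)\to X'^r$ have dimension at most $r$. Consequently $\Sht^r(D)$ is flat over $X'^r$, and $\Sht^r(D)\to\mathcal P$ is a regular local immersion of codimension $r$. Its normal bundle has a filtration with graded pieces $\ell_1,\dots,\ell_r$.
\end{lemma}
\begin{proof}
Let $V$ be a smooth irreducible variety with an unramified map to a fiber. At each $\kb$-point of $D$, the bundles $\cE_i$ and $\cE'_i$ define two vertices of the tree of $\mathrm{PGL}_2$. After shrinking $V$, their distances are constant. We may also assume that each step from $i$ to $i-1$ points towards the other vertex either everywhere on $V$ or nowhere. Let $d_i$ be the sum of the distances. Then $d_r=d_0$.

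Along any tangent vector of $V$ the triple $(\cE_r,\cE'_r,\varphi_r)$ is constant, because it is a Frobenius pullback. Let $\mathcal T_i$ be the space of tangent vectors, at a given point, along which $\cF_l$ and $\cF'_l$ are constant for all $l>i$. Then $\mathcal T_0=0$. We claim that
\[
\dim\mathcal T_i/\mathcal T_{i-1}\le1+(d_{i-1}-d_i)/2 .
\]
The pair $(\cF_i,\cF'_i)$ consists of two lines, so the bound $2$ always holds. A step towards the other vertex is determined by $\varphi_i$: its line is the kernel or the image of the reduction of the primitive multiple of $\varphi_i$. If $d_{i-1}=d_i-2$, both steps are of this kind. If $d_{i-1}=d_i$, then either one step is of this kind, or a multiple of $\varphi_i$ is invertible at the leg and matches the two lines. This proves the claim.

Summing over $i$ gives $\dim V\le r$. The other assertions follow from Lemma \ref{lem:sec}.
\end{proof}

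Correspondences that are proper over the factors act on proper cycles \cite[Appendix A.1]{YZ17}. As in \cite{YZ17}, the dimension bound gives the Hecke relations.

\begin{proposition}\label{prop:hecke}
The rule $h_x\mapsto[\Sht^r(x)]$ defines an action of $\sH$ on the Chow group of proper cycles. On the $\chi$-coinvariants, $h_D$ acts as $[\Sht^r(D)]$. Its adjoint for $\langle\ ,\ \rangle_\chi$ is $\chi(\varpi_D)^{-1}h_D$.
\end{proposition}
\begin{proof}
The composite of $[\Sht^r(D)]$ and $[\Sht^r(D')]$ is represented by a $2r$-cycle on $\Sht^r(D+D')$. By Lemma \ref{lem:dim}, it is determined by its restriction to the locus where the legs avoid $D+D'$. There the correspondences are finite \'etale and satisfy the usual relations between lattices. These are \eqref{eq:hecke}, with $\chi(\varpi_x)$ replaced by $\cE\mapsto\cE(x)$. Modulo $\Pic_X(k)$, this last map is the action of the idele $\varpi_x$. Finally, $\varphi\mapsto\varphi^{-1}$ identifies the transpose of $\Sht^r(D)$ with its translate by $\varpi_D^{-1}$.
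\end{proof}

\subsection{Heegner--Drinfeld cycles}
The map $\Sht^r\to\Sht_1^r$ has a section
\[
\cL_\bullet\longmapsto(\cE_i=\cL_i\otimes\cR,\quad \cF_i=\cL_i\otimes\cR_{y_i},\quad [l,l]).
\]
The \emph{Heegner--Drinfeld cycle} $Z$ is the direct image of $[\Sht_1^r]$ under this section.

Let $\Omega\subset X'(\kb)$ be the set of points above the odd places. At such a point $t=\varpi'$ normalizes $\cR$, and $t^{-1}gt\equiv g$ modulo $\fI$ for all $g\in\cR$. So if $y_i\in\Omega$, neither $\cE_i^-$ nor the transport of $\Lambda$ and $\Delta$ depends on the modification $\cF_i$.

For $I\subset\{1,\dots,r\}$ and $o\in\Omega^I$, let $\Sht_1^o\subset\Sht_1^r$ be the locus where $y_i=o_i$ for all $i\in I$. Let $Y_o$ classify its points together with arbitrary modifications $\cF_i$ of $\cL_i\otimes\cR$ for $i\in I$. Then $Y_o$ is smooth of dimension $r$, and it maps to $\Sht^r$ by the preceding paragraph. The map is finite, by Lemma \ref{lem:sec} applied with the steps $i\in I$ omitted. Put
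\[
Z^\kappa=\sum_I\sum_{o\in\Omega^I}\kappa^{\#I}[Y_o],\qquad Z^\natural=Z^{1/2}.
\]
Thus $Z^0=Z$.

\subsection{Two computations in rank one}
Let $B=\sum m_xx$ be an effective divisor of degree $m$ on $X$. Consider chains $(E_0,y_1,\dots,y_r,E_r)$ of effective divisors of degree $m$ on $X'$ with
\[
E_i-y_i=E_{i-1}-\sigma y_i\ge0 .
\]
The chains with $E_r=\ta E_0$ form a finite scheme, since the norm of $E_0$ is then Frobenius-invariant. Let $\cD^r_B$ be the open and closed part where this norm is $B$.

Let $V_B$ be the space of symmetric functions on the set of $P\in X'(\kb)^m$ with $\sum\nu(P_l)=B$. Let $\sigma_l$ conjugate the $l$-th coordinate. Define commuting operators on $V_B$ by $H_xf(P)=\sum f(\sigma_lP)$, where the sum is over the $l$ with $P_l$ above $x$.

\begin{lemma}\label{lem:length}
The part of $\cD^r_B$ where $y_i$ lies above $x_i$ for all $i$ has length $\Tr(\Fr\circ H_{x_1}\cdots H_{x_r}\mid V_B)$. Moreover,
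\[
\Tr\big(\Fr\circ\, e^{\sum t_xH_x}\mid V_B\big)=\prod_{\delta_x=0}\ \sum_{i=0}^{m_x}\eta_x(\varpi_x)^ie^{(m_x-2i)t_x\deg x}\ \prod_{\delta_x>0}e^{m_xt_x\deg x}.
\]
\end{lemma}
\begin{proof}
The scheme $\mathcal C$ of all chains is finite flat over the symmetric power $X'_m$, hence Cohen--Macaulay. So the lengths are the multiplicities of the intersection of $\mathcal C\to X'_m\times X'_m$ with the graph of Frobenius.

For $(l_1,\dots,l_r)\in\{1,\dots,m\}^r$, conjugating the coordinates $l_1,\dots,l_r$ in turn defines a finite map $X'^m\to\mathcal C$. The direct images of the fundamental classes add up to $m!\,[\mathcal C]$, as one sees over the generic points of $X'_m$. The flat pullback of the graph of Frobenius to $X'^m\times X'^m$ is the sum of the graphs of $\varsigma\circ\Fr$ for $\varsigma\in S_m$. These graphs are transversal to the graph of $\sigma_{l_r}\cdots\sigma_{l_1}$. By the projection formula, the length is
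\[
\frac1{m!}\,\#\{(\varsigma,l_\bullet,P):\ \sigma_{l_r}\cdots\sigma_{l_1}P=\varsigma\Fr P,\ P_{l_i}\text{ lies above }x_i\}.
\]
This is the stated trace.

The space $V_B$ is the tensor product of the spaces $\operatorname{Sym}^{m_x}\C[\nu^{-1}(\bar x)]$ over the points $\bar x\in X(\kb)$. Take the basis of monomials in the eigenvectors of $\sigma$. Only monomials that have the same exponents at all $\bar x$ above a given $x$ contribute to the trace. This gives the second formula.
\end{proof}

\begin{lemma}\label{lem:chern}
Let $Y\to X'^r$ be proper and \'etale of degree $2L(\eta,0)$. Let $\cJ_i$ be line bundles of degree $m$ on $X'\times Y$ with $\cJ_i=\cJ_{i-1}(y_i-\sigma y_i)$ and $\cJ_r\cong\ta\cJ_0$. Then
\[
\deg\prod_{i=1}^rc_1(y_i^*\cJ_i)=2\frac{d^r}{dt^r}\Big|_{t=0}e^{mt}L(\eta,2t/\log q).
\]
\end{lemma}
\begin{proof}
On $H^2(X'\times Y,\mathbb Q_\ell(1))$ the map $\tau^*$ acts as $\mathsf a\otimes1$, where $\mathsf a=q\Fr^{-1}$. The invariants of $\mathsf a$ on $H^*(X'_{\kb})$ are spanned by the $\sigma$-invariant class $\mathsf x\in H^2$ of degree one. Let $H^-$ be the part of $H^*(X'_{\kb})$ where $\sigma=-1$. By Poincar\'e duality, the superdeterminant of $1-e^{-2t}\mathsf a$ on $H^-$ is $L(\eta,2t/\log q)^{-1}$.

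For an endomorphism $A$ of $H^-$, let $[A]_j$ be the pullback along $(\mathrm{id},y_j)$ of its kernel in $H^-\otimes H^-$. The class of $y_j-\sigma y_j$ is $2[1]_j$. Put $\mathsf b=(\mathsf a-1)^{-1}$. Solving $(\tau^*-1)c_1(\cJ_0)=2\sum_j[1]_j$ gives
\[
c_1(\cJ_i)=m\mathsf x+2\sum_j[\mathsf b+\one_{j\le i}]_j .
\]

Expand the product over $X'^r$. Each index $i$ chooses either $m\mathsf x$ or an index $j$. A term vanishes unless every factor $X'$ carries an even number of classes from $H^-$. So the indices that do not choose $m\mathsf x$ are permuted by $i\mapsto j$. By the Lefschetz formula, a cycle of this permutation contributes the supertrace of the product of its endomorphisms.

Let $S_n(\mathsf b)$ be the sum of $\prod_i(\mathsf b+\one_{\varsigma(i)\le i})$ over the cyclic permutations $\varsigma$ of $\{1,\dots,n\}$. Then $S_1=\mathsf b+1$. Inserting $n+1$ into a cycle replaces one factor by $\mathsf b(\mathsf b+1)$. Hence $S_{n+1}=\mathsf b(\mathsf b+1)\,\partial_{\mathsf b}S_n=-\mathsf a\,\partial_{\mathsf a}S_n$, and
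\[
\sum_{n\ge1}\frac{(2t)^n}{n!}S_n=-\log\frac{1-e^{-2t}\mathsf a}{1-\mathsf a}.
\]
By the exponential formula, the integral over $X'^r$ is the $r$-th derivative at $0$ of $e^{mt}L(\eta,2t/\log q)/L(\eta,0)$. Multiply by the degree of $Y$.
\end{proof}

\subsection{Intersection numbers}

\begin{theorem}\label{thm:intersection}
Let $D$ be an effective divisor on $X-\Sigma$ and let $z\in\A'^\times$. Then
\[
([\Sht^r(D)]*Z\cdot zZ^\kappa)=(-\log q)^{-r}\frac{d^r}{ds^r}\Big|_{s=0}\sum_{(\alpha,b)}\Phi(\alpha z)\,w(b,\Nm z).
\]
The sum is over the pairs $(\alpha,b)\in F'\times F$ with $(\Nm\alpha-b)\Nm z\in\varpi_DU$, and only finitely many terms are non-zero.
\end{theorem}
\begin{proof}
\emph{Step 1: decomposition.} Fix $I$ and $o$. The contribution of $Y_o$ is the degree of the Gysin pullback of $[\Sht^r(D)]$ to $\Sht_1^r\times zY_o$. The base change of $\Sht_1^r\times zY_o\to\Sht^r\times\Sht^r$ to $\mathcal P$ is a map $Y_o\to\mathcal P$ of smooth stacks, of the same codimension. So the contribution is the intersection number of $Y_o$ with the regular local immersion $\Sht^r(D)\to\mathcal P$ \cite[Chapter 6]{Ful98}.

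The fiber product classifies a point $\cL_\bullet\in\Sht_1^o$ together with compatible maps $\varphi_i\colon\cL_i\otimes\cR\to z^{-1}\cL_i\otimes\cR$. For $i\in I$ we have $\cV_{i-1}=\cV_i$, and $\varphi_i$ is invertible near $o_i$. So $\varphi_i$ determines the free modification, and step $i$ can be omitted from the chain.

Write $\varphi_i=\alpha+\beta_ij_0$. Then $\alpha$ is a section of $z^{-1}\fd^{-1}$, and $\beta_i$ is a section of
\[
\cJ_i=z^{-1}\gamma'\fd^{-1}\otimes\cL_i\otimes\sigma^*\cL_i^{-1}.
\]
The sheaf $\cV_i$ is the kernel of a map from $z^{-1}\fd^{-1}\oplus\cJ_i$ to the constant torsion sheaf $z^{-1}(\fd^{-1}/\cO')$. This map is compatible with the chain and with Frobenius. The subsheaf $\cV_i^\flat$ is the preimage of $\cJ_i(-y_i)=\cJ_{i-1}(-\sigma y_i)$, so $\ell_i=y_i^*\cJ_i$.

Both $\alpha$ and $b=\Nm\beta_i$ are Frobenius-invariant. They are therefore locally constant, with values in $F'$ and $F$. The conditions on $\Nrd\varphi$ say $(\Nm\alpha-b)\Nm z\in\varpi_DU$. Let $W(\alpha,b)$ be the corresponding piece of the fiber product. It is the open and closed part of $\Sec(\cJ)$ where $\Nm\beta_0=b$ and
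\begin{equation}\label{eq:cong}
z\,l^{-1}\varphi_0\,l\in1+\breve\fI_x\quad\text{for all }x,
\end{equation}
where $l$ is a local generator of $\cL_0$. By Frobenius invariance, \eqref{eq:cong} can be tested at a single $\kb$-point above each $x$. By Lemma \ref{lem:cong}, $W(\alpha,b)$ is empty unless $\Phi(\alpha z)=1$. We now assume this, and we put $t=-s\log q$.

\emph{Step 2: the terms with $b=0$.} Here $\beta_i=0$ at all geometric points. (If $X'_{\kb}$ is disconnected, use that Frobenius exchanges its components.) The zero section of $\Sec(\cJ)$ is open and closed. So $W(\alpha,0)=\Sht_1^o$, by Lemma \ref{lem:cong}.

Its normal bundle in $Y_o$ is $\bigoplus_{i\in I}\ell_i$. By Lemma \ref{lem:dim} and the excess intersection formula, it contributes $\deg\prod_{i\notin I}c_1(\ell_i)$. Apply Lemma \ref{lem:chern} with $r-\#I$ legs, and sum over $I$ and $o$ with the weights $\kappa^{\#I}$. The result is
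\[
2\frac{d^r}{dt^r}\Big|_{t=0}e^{(\deg\cJ_0+\kappa\#\Omega)t}L(\eta,2t/\log q).
\]
Here $\deg\cJ_0=\sum m_x(\Nm z)\deg x$. Since $\varepsilon=(-1)^r$, formula \eqref{eq:const} shows that this is the $r$-th derivative of $w(0,\Nm z)$ in $t$.

\emph{Step 3: the terms with $b\ne0$.} Put $m_x=m_x(b\Nm z)$ and $B=\sum m_xx$. If $B$ is not effective, both sides vanish. Otherwise the divisors $E_i$ of the $\beta_i$ define a map
\[
W(\alpha,b)\to\cD_B^{\,r-\#I}.
\]
This map is \'etale. Indeed, suppose the legs and the $E_i$ are lifted along a square-zero extension. Then $\cL_\bullet$ lifts uniquely. The lift of $\beta_r=\ta\beta_0$ is forced, and it has divisor $E_r$. It successively determines lifts of $\beta_{r-1},\dots,\beta_0$ with the prescribed divisors.

We count the fiber over a given $\kb$-point. By Tsen's theorem and Hilbert 90, choose rational functions $\beta,f$ on $X'_{\kb}$ with $\Nm\beta=b$ and $\tau\beta/\beta=\bar f/f$. For a point of the fiber, trivialize $\cL_0$ generically so that $\beta_0=\beta$. This is possible by Hilbert 90, uniquely up to a function on $X_{\kb}$. Then $\cL_0=\cO(M)$ for a divisor $M$. The isomorphism $\cL_0^\phi\to\cL_r$ is multiplication by $f$ times a function on $X_{\kb}$.

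The divisor $E_0$ prescribes $M-\sigma M$. Such $M$ exist, since $E_0$ has norm $B$. Modulo pullbacks from $X_{\kb}$, they are classified by their parities at the ramified $\kb$-points, which are arbitrary. Because $E_r=\ta E_0$, the degree zero divisor
\[
\ta M-M+Q-\dv f-\sum_{i=1}^ry_i
\]
is $\sigma$-invariant. For a shtuka structure to exist, it must be a pullback from $X_{\kb}$, that is, even at every ramified point. When it is, Lang's theorem for $\Pic_X$ shows that the remaining choices form a torsor under the groupoid $\Pic_X(k)$. They give one point of $\Sec(\cJ)$, with no automorphisms.

Let $x$ be ramified, and let $r_x$ be the number of legs above $x$, including those in $I$. Frobenius permutes the points above $x$ cyclically. So the parity conditions above $x$ have two solutions if $\deg_xu+\deg_xf+r_x$ is even, and none otherwise. By Lemma \ref{lem:parity} the number of solutions is
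\begin{equation}\label{eq:count}
1+\varepsilon_x\eta_x(b)(-1)^{r_x}.
\end{equation}
By Lemma \ref{lem:cong}, condition \eqref{eq:cong} is automatic, except at the ramified places with $c_x=m_x=0$. At such a place $r_x=0$ and $\varepsilon_x=1$. Also $\eta_x(b)=1$, because $b/\Nm\alpha\in1+\fp_x^{\delta_x}$. The two solutions differ at every point above $x$, so exactly one of them satisfies \eqref{eq:cong}. The cardinality of the fiber is therefore the product of \eqref{eq:count} over the set $R'$ of the other ramified places.

In particular $W(\alpha,b)$ is finite. It is cut out by $r$ equations in a smooth stack of dimension $r$, so its contribution is its length. Apply Lemma \ref{lem:length} and sum over $I$ and $o$. A leg above $x$ contributes $H_x$ if it is not in $I$, and $\kappa_x\deg x$ if it is. Expanding the product of the factors \eqref{eq:count}, we obtain
\[
\sum_{J\subset R'}\ \prod_{x\in J}\varepsilon_x\eta_x(b)\cdot\Tr\Big(\Fr\circ\Big(\sum_x\pm(H_x+\kappa_x\deg x)\Big)^r\ \Big|\ V_B\Big),
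\]
where the sign is negative exactly for $x\in J$. By the second formula of Lemma \ref{lem:length} and \eqref{eq:w}, this is the $r$-th derivative of $w(b,\Nm z)$ in $t$ at $0$.
\end{proof}

\section{Spectral decomposition and the key identity}\label{sec:key}

\subsection{The projector onto $\pi$}
The next lemma uses the Eisenstein ideal of \cite[\S4.1]{YZ17}, in a ray class form similar to that of \cite{Bie26}.

\begin{lemma}\label{lem:projector}
There is $e_\pi\in\sH$ with $\lambda_\pi(e_\pi)=1$ and the following property. For every function $\Xi$ on $\GL_2(F)\backslash\GL_2(\A)/K$ with the central character of $\pi$, the function $e_\pi\Xi$ is the orthogonal projection of $\Xi$ to $\pi^K$.
\end{lemma}
\begin{proof}
For $k\in\prod K_x$, the constant term of $\Xi$ at $a(y)k$ depends only on the class of $y$ in a fixed ray class group $\mathrm{Cl}$. On constant terms, $\sH$ acts through the homomorphism
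\[
\sH\to\C[\mathrm{Cl}],\qquad h_x\mapsto q_x[\varpi_x]+\chi(\varpi_x)[\varpi_x]^{-1}.
\]
So its kernel sends every $\Xi$ to a cusp form.

The ring $\C[\mathrm{Cl}]$ is integral over the image. If $\lambda_\pi$ vanished on the kernel, it would therefore extend to a character of $\C[\mathrm{Cl}]$. Then $\pi$ would have the Satake parameters of an Eisenstein series outside $\Sigma$, contrary to \cite[Theorem 4.4]{JS81}. So the kernel contains an element $e_1$ with $\lambda_\pi(e_1)=1$.

The cusp forms of level $K$ form a finite-dimensional space. By strong multiplicity one, some $e_2\in\sH$ projects it onto $\pi^K$. Put $e_\pi=e_2e_1$. Then $e_\pi\Xi\in\pi^K$, and $(e_\pi\Xi,\varphi)=(\Xi,\varphi)$ for all $\varphi\in\pi^K$.
\end{proof}

\subsection{The key identity}

\begin{theorem}[Key identity]\label{thm:key}
For every $f\in\sH$,
\[
\langle f*Z,Z^\kappa\rangle_\chi=(-\log q)^{-r}\frac{d^r}{ds^r}\Big|_{s=0}W_{f\Xi_s}(1).
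\]
\end{theorem}
\begin{proof}
We may take $f=h_D$. The standard coset representatives give $W_{h_D\Xi_s}(1)=q^{\deg D}W_{\Xi_s}(a(\varpi_D))$. By Proposition \ref{prop:hecke} and Theorem \ref{thm:intersection}, it suffices to show that this equals
\begin{equation}\label{eq:unfold}
\int_{F'^\times\backslash\A'^\times}\chi(z)\sum_{\substack{\zeta\in F^\times\\ \zeta\Nm z\in\varpi_DU}}\ \sum_{\alpha\in F'}\Phi(\alpha z)\,w(\Nm\alpha-\zeta,\Nm z)\,dz .
\end{equation}
If $\eta(\varpi_D)=-1$, both expressions vanish. Otherwise write $\varpi_D=\zeta_0\Nm h$ with $\zeta_0\in F^\times$ and $h\in\A'^\times$. By Hasse's norm theorem, the elements $\zeta$ that occur form the coset $\zeta_0\Nm F'^\times$. Unfolding the sum over $\zeta$ gives an integral over $H(F)\backslash h\Nm^{-1}(U)$. By \eqref{eq:m} and the choice of measures, \eqref{eq:unfold} equals
\[
\int_{[H]}\chi(th)\sum_{\alpha\in F'}\Phi(\alpha th)\,w(\Nm\alpha-\zeta_0,\Nm h)\,dt.
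\]
On the other hand, $\Xi_s(n(t)a(\varpi_D))=\Xi_s(n(t/\zeta_0)a(\Nm h))$. Multiplying the Fourier expansions of $\Theta$ and $E$ shows that $W_{\Xi_s}(a(\varpi_D))$ is $|\Nm h|=q^{-\deg D}$ times the same integral.
\end{proof}

\subsection{Proof of the main theorem}
Apply Theorem \ref{thm:key} to $fe_\pi$. By Lemma \ref{lem:projector} and Theorem \ref{thm:analytic},
\[
\langle f*Z_\pi,Z^\kappa\rangle_\chi=\lambda_\pi(f)\,\frac C{(-\log q)^r}\,\frac{d^r}{ds^r}\Big|_{s=0}\Big(\sL(s)\prod_{x\ \mathrm{odd}}\cosh\big((\tfrac12-\kappa)s\log q_x\big)\Big).
\]
For $\kappa=\frac12$ this is \eqref{eq:main}.

For $\kappa=0$, take for $f$ the adjoint $e_\pi^*$ of $e_\pi$. By Proposition \ref{prop:hecke} it is also the adjoint for the Petersson product, so $\lambda_\pi(e_\pi^*)=1$. The left side is then $\langle Z_\pi,Z_\pi\rangle_\chi$, which proves \eqref{eq:self}. The case $\kappa=0$ also shows that $Z_\pi$ is a $\lambda_\pi$-eigenvector modulo the radical of the pairing on $\sH*Z$. \qed

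\begin{remark}\label{rem:compare}
We compare normalizations; this is not used above. Suppose that $\chi=1$ and that the hypotheses of \cite{Bie26} hold. Then $\sum n_xx$ is the conductor of $\pi$, say of degree $N$, and $\deg\ff=2N$. An $\cR$-bundle is a rank two bundle with $\Gamma_0$-structure along the conductor. The operation $\phi$ is Frobenius followed by an Atkin--Lehner twist at the inert places of the conductor.

The pairing used there differs from \eqref{eq:pairing} in two ways. The measure contributes the index $q_x^{n_x}/L(\eta_x,1)$ at each place of the conductor. The level structure on $\Delta$ contributes the degree $2$ at each ramified place. Multiplying $C$ by these factors gives
\[
\frac{q^{2-2g+\rho/2-N}}{2L(\pi,\Ad,1)}\prod_{n_x\ge2}L(\pi_x,\Ad,1).
\]
For square-free conductor this is the constant of \cite[Theorem 1.2]{YZ19}.
\end{remark}

\end{document}
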